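\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\co[1]{\overline{#1}}
\newcommand\sd{\mathbin{\triangle}}
\newcommand\F{\mathcal F}
\newcommand\C{\mathcal C}

\title{Branch-width of graphs of bounded genus\\ is computable in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The branch-width of a graph is the least $k$ such that its edge set can be split recursively along cuts with at most $k$ vertices.
We prove that an optimal branch-decomposition of a graph embedded in a fixed surface can be found in polynomial time.
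The running time is $2^{O(g^2)}n^{O(g+1)}$, where $n$ is the size of the graph and $g$ is the Euler genus of the surface.
Seymour and Thomas [Combinatorica, 1994] gave a polynomial-time algorithm for planar graphs, and our result settles the open problem of extending their theorem to other surfaces.
The algorithm also applies to branch-width of hypergraphs and to carving-width of graphs.
It is built on the recursion along cuts with two titanic sides, which Korhonen and Oum used to prove that branch-width of connectivity functions is fixed-parameter tractable.
\end{abstract}

\section{Introduction}\label{sec:intro}
In 1994, Seymour and Thomas~\cite{ST} proved that computing branch-width is NP-hard, and that their ``ratcatcher'' algorithm computes it in polynomial time for planar graphs.
Their theorem left the following question open; see \cite{Inkmann,TW} for attempts to go beyond the plane.
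\begin{quote}
Can the branch-width of a graph embedded in a fixed surface be computed in polynomial time?
\end{quote}
We show that the answer is yes for every surface, and that it remains yes for hypergraphs.

Let $H$ be a hypergraph with vertex set $V$ and hyperedge set $E$; distinct hyperedges may contain the same vertices.
A vertex \emph{meets} a set $X\subseteq E$ if it lies in a member of $X$.
We write $\co X=E-X$.
The \emph{order} $\lambda(X)$ of $X$ is the number of vertices that meet both $X$ and $\co X$.
A \emph{branch-decomposition} of $H$ is a tree whose leaves are the hyperedges and whose other nodes have degree~$3$.
Each edge of the tree divides the leaves into two sets $X$ and $\co X$, and the \emph{width} of the decomposition is the largest order of such a set.
The \emph{branch-width} of $H$ is the least width of a branch-decomposition, or $0$ if $\abs E\le1$.

The \emph{incidence graph} of $H$ is the bipartite graph on $V\cup E$ that joins each hyperedge to its vertices.
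An \emph{embedding} of $H$ is an embedding of its incidence graph in a surface, which for graphs is the usual notion.
The \emph{size} of $H$ is the number of nodes and edges of its incidence graph.

\begin{theorem}\label{thm:main}
Given a hypergraph of size $n$ with at least two hyperedges, embedded in a surface of Euler genus at most $g$, we can find a branch-decomposition of minimum width in time $2^{O(g^2)}n^{O(g+1)}$.
\end{theorem}

For fixed $g$ the embedding need not be given, since it can be found in linear time~\cite{Mohar}.
Applying Theorem~\ref{thm:main} to the dual hypergraph yields a second result, which Seymour and Thomas also proved in the planar case.

\begin{corollary}\label{cor:carving}
For every fixed $g$, the carving-width of a graph of Euler genus at most $g$ can be computed in polynomial time.
\end{corollary}

For planar graphs, Gu and Tamaki~\cite{GT} construct an optimal branch-decomposition in time $O(n^3)$.
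To our knowledge, no exact polynomial-time algorithm was known for any other surface.
Inkmann~\cite{Inkmann} studied extensions of the ratcatcher method to surfaces.
Feige, Hajiaghayi, and Lee~\cite{FHL} gave a constant-factor approximation for every proper minor-closed class.
Thilikos and Wiederrecht~\cite{TW} obtained an additive approximation for classes that exclude both a toroidal graph and a projective-planar graph as minors; such classes contain neither all toroidal nor all projective-planar graphs.

The exact algorithms for general graphs are exponential in the number of vertices~\cite{KKT} or in the width $k$.
Among the latter, the recent algorithm of Korhonen and Oum~\cite{KO} runs in time $2^{O(k^2)}n^{O(1)}$ and handles arbitrary connectivity functions.
On a fixed surface $k$ can be of order $\sqrt n$, so neither bound is polynomial.

\paragraph{Outline of the algorithm.}
We take the following idea from Korhonen and Oum.
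If both sides of a cut are titanic, meaning that neither can be divided into three sets of smaller order, then some optimal decomposition displays the cut, and the two sides can be solved separately.
Their method for finding such a cut takes time exponential in its order, and so does the algorithm that they call when no cut is found.
On a surface we replace both by one polynomial-time procedure.

We list polynomially many sets of hyperedges, the most important of which are bounded by $O(g+1)$ shortest paths.
We mark the singletons, and then repeatedly mark a listed set of order at most $k$ if it is contained in the union of two marked sets.
This is the loose tangle rule of Oum and Seymour~\cite{OS}, restricted to our list.
If $E$ gets marked, we obtain a decomposition of width at most $k$.
Otherwise we examine the listed cuts of order less than $k/2$ with no marked side.
We prove that one of least order has two titanic sides, so that we can recurse, and that if there is none, then the branch-width exceeds $k$.

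Both statements are proved by extending the marks from the list to all cuts.
The extension is not required to be a tangle.
It only has to satisfy a parity condition, which is linear and is therefore preserved when a curve is replaced by a homologous one.
The condition is related to the slopes of Robertson and Seymour~\cite{RS11}.
We use shortest paths in homology covers as Erickson and Nayyeri~\cite{EN} do, and the step of handing a region to a neighbouring part goes back to work on connected decompositions~\cite{ST,MT}.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} contains the known results that we use and describes cuts as curves on the surface.
Section~\ref{sec:mark} introduces the marking rule and the parity condition.
Section~\ref{sec:extend} reduces this condition to cuts of bounded topological complexity, and Section~\ref{sec:straight} reduces these to the listed sets.
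In Section~\ref{sec:titanic} we find the titanic cuts, and in Section~\ref{sec:alg} we assemble the algorithm.
Applications and open problems follow in Sections~\ref{sec:app} and~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}
The function $\lambda$ is symmetric and submodular, and hence
\begin{equation}\label{eq:posi}
\lambda(X)+\lambda(Y)\ge\lambda(X-Y)+\lambda(Y-X).
\end{equation}
The \emph{sides} of a set $X\subseteq E$ are $X$ and $\co X$.
The parts of a tripartition may be empty.
A nonempty proper subset $A$ of $E$ is \emph{titanic} if every tripartition of $A$ has a part of order at least $\lambda(A)$.
The notion is due to Robertson and Seymour~\cite{RS10}.
We obtain $H\lhd A$ from $H$ by replacing $A$ with one hyperedge, consisting of the vertices that meet both $A$ and $\co A$.
Part~(i) of the next theorem builds on a lemma of Geelen, Gerards, Robertson, and Whittle~\cite{GGRW03}.

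\begin{theorem}[Korhonen and Oum~\cite{KO}]\label{thm:KO}
Let $H$ be a hypergraph of size $n$.
\begin{enumerate}[label=\rm(\roman*),nosep]
\item If $A$ and $\co A$ are titanic, then $H$ has branch-width at most $k$ if and only if both $H\lhd A$ and $H\lhd\co A$ do. Their decompositions are combined by gluing at the two new leaves.
\item In time $2^{O(\lambda(A))}n^{O(1)}$ we can confirm that $A$ is titanic or find a tripartition of $A$ into sets of order less than $\lambda(A)$.
\item In time $2^{O(k^2)}n^{O(1)}$ we can find a branch-decomposition of width at most $k$ or confirm that none exists.
\end{enumerate}
\end{theorem}

\begin{theorem}[Robertson and Seymour~\cite{RS10}; see also \cite{GGRW06}]\label{thm:tangle}
If the branch-width exceeds $w$, then there is a family $\mathcal T$, called a \emph{tangle}, that consists of exactly one side of each set of order at most $w$, contains each singleton of order at most $w$, and has no three members with union $E$.
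\end{theorem}

Until Section~\ref{sec:alg}, we assume that the incidence graph of $H$ is connected, has an edge, and is embedded in a surface of Euler genus at most $g$.
We may assume that all faces are discs.
A \emph{corner} is an angle between two consecutive edges of the incidence graph at a vertex $v\in V$.
It lies in a face, and it lies \emph{between} two hyperedges, which may coincide.
Let $\Gamma$ be the bipartite graph whose nodes are the vertices and the faces, with one edge for each corner, joining its vertex to its face.
Then $\Gamma$ is embedded in the same surface, and its faces are discs, one around each hyperedge.
We regard sets of corners as subgraphs of $\Gamma$ without isolated nodes and add them modulo~$2$.
The word \emph{vertex} always means an element of $V$.
We write $\beta(K)$ for the cycle rank of a graph $K$.

The \emph{border} $\partial X$ of $X\subseteq E$ is the set of corners between $X$ and $\co X$.
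It has even degrees, and $\lambda(X)$ is the number of vertices on it.
In particular $\lambda(X)\le\abs{\partial X}/2$, and $\partial Y\subseteq\partial X$ implies $\lambda(Y)\le\lambda(X)$.
We have $\partial(X\sd Y)=\partial X+\partial Y$, and $\partial X$ determines $X$ up to complementation.
By Euler's formula, the borders form a subspace of codimension at most $g$ in the cycle space of $\Gamma$.
Thus we can compute a linear map $h$ from sets of corners to $\mathbb F_2^g$ such that a subgraph $K$ with even degrees is a border if and only if $h(K)=0$.

The \emph{regions} of a set $K$ of corners are the classes of the equivalence relation on $E$ generated by having a common corner outside $K$.
So $\partial Y\subseteq K$ if and only if $Y$ is a union of regions of $K$.
Comparing dimensions, we see that the number $p$ of regions satisfies
\begin{equation}\label{eq:regions}
\beta(K)-g+1\le p\le\beta(K)+1.
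\end{equation}
A set $X$ is a \emph{bond} if $\partial X$ has exactly two regions, which are then $X$ and $\co X$.
If $\partial X$ has three or more regions, then the border of one of them is a nonempty proper subset of $\partial X$.
Hence every border can be partitioned into borders of bonds in polynomial time.

\begin{lemma}\label{lem:regions}
\leavevmode
\begin{enumerate}[label=\rm(\roman*),nosep]
\item If $X$ is a bond, then we can embed $H\lhd X$ and $H\lhd\co X$ in the same surface as $H$ in polynomial time.
\item If $t\ge g+10$ and $K$ contains at most $3t$ vertices, then at most $8$ regions of $K$ have order at least $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each corner outside $K$, draw a new edge inside its face, running along the corner and joining the two hyperedges.
These edges can be drawn without crossings, and they connect each region of $K$.
Contracting regions and deleting surplus edges proves (i), with $K=\partial X$.
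It also embeds the simple bipartite graph that joins the $p$ regions of order at least $t$ to the vertices on their borders.
By Euler's formula $pt\le2(p+3t+g)$, and so $p\le 8$.
\end{proof}

\section{Marking branched sets}\label{sec:mark}
A set $X\subseteq E$ is \emph{$w$-branched} if it is empty or is the leaf set of a rooted binary tree in which the leaves below each node form a set of order at most $w$.
If $E$ is $w$-branched, then its tree gives a branch-decomposition of width at most $w$.
A \emph{$w$-cover} of $X$ is a $w$-branched superset of $X$ together with its tree.
The following is a standard uncrossing argument; compare~\cite{OS}.

\begin{lemma}\label{lem:cover}
Given $w$-covers of $A$ and $B$, and a set $C\subseteq A\cup B$ of order at most $w$, we can find a $w$-cover of $C$ in polynomial time.
\end{lemma}
\begin{proof}
Let $P$ and $Q$ be the given $w$-branched sets.
By submodular minimization~\cite{Schrijver}, find a set $D$ of least order with $C\subseteq D\subseteq P\cup Q$.
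For $Y\subseteq P\cup Q$ we have $\lambda(Y\cup D)\ge\lambda(D)$, and so $\lambda(Y\cap D)\le\lambda(Y)$.
Thus $P\cap D$ and $Q\cap D$ are $w$-branched, and we may assume that $P\cup Q=D$.

Find a set $P'$ of least order with $P-Q\subseteq P'\subseteq P$.
By the same argument, $P'$ is $w$-branched.
For $Y\subseteq Q$ we have $\lambda(P'-Y)\ge\lambda(P')$, so \eqref{eq:posi} gives $\lambda(Y-P')\le\lambda(Y)$.
Hence $Q-P'$ is $w$-branched.
The set $D$ has order at most $w$ and is the disjoint union of $P'$ and $Q-P'$.
\end{proof}

Let $\F$ be a family of sets of order at most $k$ that is closed under complementation and contains $\emptyset$ and all singletons.
The \emph{marking procedure} starts by marking $\emptyset$, the singletons, and possibly other members for which a $k$-cover is known.
While some unmarked member is contained in the union of two marked members, it marks that member.
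By Lemma~\ref{lem:cover}, it finds a $k$-cover of every marked set in time polynomial in $n$ and $\abs\F$.

Suppose that $E$ stays unmarked, so that no member has both sides marked.
For $X\in\F$, let $\chi(X)=0$ if $X$ is marked, $\chi(X)=1$ if $\co X$ is marked, and $\chi(X)=*$ otherwise.
In the last case $X$ is \emph{undecided}.
We add $0$ and $1$ modulo $2$, and set $*+a=*$.
If $X'$ and $Y'$ are sides of $X$ and $Y$, then $X'\sd Y'$ is a side of $X\sd Y$ contained in $X'\cup Y'$.
It follows that
\begin{equation}\label{eq:xor}
\chi(X\sd Y)=\chi(X)+\chi(Y)\quad\text{whenever }X,Y,X\sd Y\in\F\text{ and }\chi(Y)\ne*.
\end{equation}

A \emph{triple} is a tripartition $(A,B,C)$ of $E$.
Its \emph{order} is the largest order of its parts, and its \emph{border} is $\partial A\cup\partial B\cup\partial C$.
A map $\psi$ with values in $\{0,1,*\}$ is \emph{consistent} on the triple if either at least two of $\psi(A),\psi(B),\psi(C)$ are $*$, or none is $*$ and their sum is $1$.
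A \emph{$w$-parity} is a map $\psi$ on all sets of order at most $w$ that has $\psi(\emptyset)=0$ and is consistent on all triples of order at most $w$.
It is \emph{total} if it does not take the value $*$.
Note that $\psi(\co X)=\psi(X)+1$.
If $X$ and $Y$ are disjoint, $\psi(Y)\ne*$, and $\psi(X)$ and $\psi(X\cup Y)$ are defined, then $\psi(X\cup Y)=\psi(X)+\psi(Y)$.

\begin{lemma}\label{lem:no}
If some $k$-parity takes the value $0$ on every singleton, then $E$ is not $k$-branched.
\end{lemma}
\begin{proof}
By induction on the tree, every $k$-branched set has value $0$. But $E$ has value $1$.
\end{proof}

\begin{lemma}\label{lem:add}
If $\varphi$ is a total $w$-parity and $X$, $Y$, $X\sd Y$ have order at most $w$, then $\varphi(X\sd Y)=\varphi(X)+\varphi(Y)$.
\end{lemma}
\begin{proof}
Consider the four sets $X\cap Y$, $X-Y$, $Y-X$, $\co{X\cup Y}$.
Any two of them can be written as $P-Q$ and $Q-P$, where $P$ and $Q$ are sides of $X$, $Y$, or $X\sd Y$.
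By \eqref{eq:posi}, at most one of the four has order more than $w$.
Complementing $X$ or $Y$ if necessary, we may assume that the first three have order at most $w$.
Each of $X$, $Y$, $X\sd Y$ is the disjoint union of two of these three, and the identity follows.
\end{proof}

\section{Extending a parity from tame sets}\label{sec:extend}
Let $c=O(g+1)$ be an integer with $c\ge g+8$, to be fixed in the proof below.
A set or a triple is \emph{tame} if its border has cycle rank at most $c$.
By \eqref{eq:regions}, all bonds are tame.

\begin{proposition}\label{prop:extend}
Let $t\ge g+10$ and $t-1\le w\le2t$, and let $\varphi$ be a total $(t-1)$-parity.
Let $\psi$ be a map on the tame sets of order at most $w$ that is consistent on all tame triples of order at most $w$ and equals $\varphi$ on the tame sets of order less than $t$.
Then $\psi$ extends to a $w$-parity that equals $\varphi$ on all sets of order less than $t$.
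Moreover, if $\psi(X)=*$, then $\psi(X')=*$ for some tame set $X'$ with $\partial X'\subseteq\partial X$.
\end{proposition}
\begin{proof}
Call a region \emph{small} if its order is less than $t$, and \emph{large} otherwise.
Each vertex on the border of a triple lies on the borders of at least two of its parts.
So the border of a set or triple of order at most $w$ contains at most $3t$ vertices, and it has at most $8$ large regions by Lemma~\ref{lem:regions}.

We use induction on the size $m$ of the border.
Assume that $\psi$ has been defined as required on the sets with fewer than $m$ corners in their border, and is consistent on the triples with fewer than $m$ corners in their border.
This gives the following rule.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Suppose that $D$ is contained in a side of $X$, that $X$, $D$, $X\sd D$ have order at most $w$, and that $\abs{\partial X\cup\partial D}<m$. If $\psi(D)\ne*$, then $\psi(X\sd D)=\psi(X)+\psi(D)$.
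\end{enumerate}

\emph{Defining $\psi$.}
Let $X$ be a set of order at most $w$ with $\abs{\partial X}=m$ that is not tame.
By \eqref{eq:regions}, $\partial X$ has a small region $Y$.
Since $\partial(X\sd Y)=\partial X-\partial Y$, we may put
\begin{equation}\label{eq:def}
\psi(X)=\psi(X\sd Y)+\varphi(Y).
\end{equation}
We check that another small region $Y'$ gives the same value.
Suppose first that $\partial Y\subseteq\partial Y'$.
Then $Y$ and $Y'$ lie on different sides of $X$, so $D=Y\cup Y'$ lies on one side of $X\sd Y$.
Also $\partial D=\partial Y'-\partial Y$, and so \ref{F1} gives $\psi(X\sd Y')=\psi(X\sd Y)+\varphi(Y)+\varphi(Y')$, as required.
The case $\partial Y'\subseteq\partial Y$ is symmetric.
If neither border contains the other, then \ref{F1} shows that both $\psi(X\sd Y)+\varphi(Y')$ and $\psi(X\sd Y')+\varphi(Y)$ equal $\psi(X\sd Y\sd Y')$, which again suffices.

By \eqref{eq:def} and induction, $\psi(\co X)=\psi(X)+1$, we have $\psi(X)=\varphi(X)$ if $\lambda(X)<t$, and the last assertion of the proposition holds for $X$.
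Equation \eqref{eq:def} also holds, by consistency, when $X$ is tame or has a shorter border.
Applying it repeatedly to $X$, and to $D$, we obtain a second rule.
\begin{enumerate}[label=(F\arabic*),start=2]
\item\label{F2} Suppose that $\lambda(X)\le w$ and $\abs{\partial X}\le m$, and that $D$ is a union of small regions of $\partial X$ on one side of $X$. Then $\psi(D)\ne*$ and $\psi(X\sd D)=\psi(X)+\psi(D)$.
\end{enumerate}

\emph{Checking consistency.}
Suppose that $\psi$ is not consistent on a triple $(A,B,C)$ of order at most $w$ whose border $K$ has $m$ corners.
Then the triple is not tame, and its parts are nonempty.
By a \emph{region of $A$} we mean a region of $K$ contained in $A$; it is also a region of $\partial A$.
Call a triple of order at most $w$ a \emph{reduction} if its border is a proper subset of $K$ and its three values arise from $\psi(A),\psi(B),\psi(C)$ by adding three elements of $\{0,1\}$ with sum $0$.
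By induction, there is no reduction.
Everything below holds for every ordering of the three parts.

\smallskip
\noindent\textbf{Claim 1.} \emph{At most $17$ regions of $\partial A$ are contained in $\co A$.}

Otherwise, one of them, say $P$, is small and contains no large region of $K$.
Then $B\cap P$ and $C\cap P$ are unions of small regions of $B$ and of $C$.
Their borders avoid the border of any other region of $\partial A$ in $\co A$.
So \ref{F1} and \ref{F2} give $\psi(P)=\psi(B\cap P)+\psi(C\cap P)$.
By \ref{F2}, the triple $(A\cup P,B-P,C-P)$ is a reduction, as its border is contained in $K-\partial P$.
This proves the claim.

\smallskip
Call a region of $A$ \emph{ordinary} if it is small and has a common corner with $B$ and a common corner with $C$.
A region of $A$ that has no common corner with $B$ is a region of $\partial C$ in $\co C$.
So by Claim~1, at most $8+2\cdot17=42$ regions of $A$ are not ordinary.

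\smallskip
\noindent\textbf{Claim 2.} \emph{Let $Y$ be a nonempty union of ordinary regions of $A$ that omits some ordinary region of $A$. Then $\lambda(B\cup Y)>\lambda(B)$ and $\lambda(C\cup Y)>\lambda(C)$.}

Suppose that $\lambda(B\cup Y)\le\lambda(B)$.
We can apply \ref{F2} to $A$ and $Y$.
We can apply \ref{F1} to $B$ and $Y$, since $\partial B\cup\partial Y$ omits the corners between $A-Y$ and $C$.
The border of $(A-Y,B\cup Y,C)$ omits the corners between $Y$ and $B$, so this triple is a reduction.
This proves the claim.

\smallskip
A \emph{link} of $A$ is a vertex that meets at least two regions of $A$ and exactly one of $B$ and $C$.
For a union $Y$ of regions of $A$, let $\ell(Y)$ be the number of links of $A$ that meet both $Y$ and $A-Y$.
Then
\begin{equation}\label{eq:links}
\bigl(\lambda(B\cup Y)-\lambda(B)\bigr)+\bigl(\lambda(C\cup Y)-\lambda(C)\bigr)=\ell(Y).
\end{equation}
Indeed, only vertices that meet $Y$ and exactly one of $B,C$ contribute to the left side, and such a vertex contributes $1$ if it meets $A-Y$ and $0$ otherwise.

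Let $A$ have $p$ regions, and let $J$ be the bipartite graph joining them to the links of $A$ that meet them.
We bound $\beta(J)$.
The disjoint union of the borders of the $p$ regions has at least as many edges as nodes.
Identifying the copies of each link removes $\abs{E(J)}-(\abs{V(J)}-p)$ nodes and leaves at least as many components as $J$ has.
The resulting graph therefore has cycle rank at least $p+\beta(J)$.
We obtain $\partial A$ from it by further identifications of nodes, and these never decrease the cycle rank.
On the other hand, $\beta(\partial A)\le p+g+16$ by Claim~1 and \eqref{eq:regions}.
Hence $\beta(J)\le g+16$.

Suppose that $p\ge44$.
By Claim~2 and \eqref{eq:links}, every ordinary region has degree at least $2$ in $J$, and so at most $42$ nodes of $J$ have degree less than $2$.
Thus the degrees of the nodes of degree at least $3$ sum to $O(g+1)$.
After deleting these nodes and the regions that are not ordinary, we are left with $O(g+1)$ paths and cycles that contain $p-O(g+1)$ regions.
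A \emph{segment} of $A$ is the union of five regions that are consecutive on one of these paths or cycles, such that all links of $A$ meeting them have degree $2$ in $J$.
Then $A$ has at least $p/5-O(g+1)$ disjoint segments and at least $p-O(g+1)$ links.

A link of $A$ that meets $B$ has degree at least $4$ in $\partial B$, and similarly for $C$.
So one of these two parts, say $B$, has $\beta(\partial B)\ge p/2-O(g+1)$.
By \eqref{eq:regions} and Claim~1, $B$ has at least $p/2-O(g+1)$ regions.
Since $\beta(K)>c$, we may take $A$ to be a part with $p\ge(c-g)/3$.
We now fix $c=O(g+1)$ so large that both $A$ and $B$ have $24$ disjoint segments, and we choose $24$ in each.

Let $Y$ be a segment of $A$.
As $\ell(Y)\le2$, Claim~2 and \eqref{eq:links} give $\lambda(B\cup Y)=\lambda(B)+1$.
Call a vertex \emph{private} to $Y$ if it meets $Y$ and exactly one of $B,C$, but does not meet $A-Y$.
Let $u(Y)$ be the number of private vertices, and let $u_B$ and $u_C$ count those meeting $B$ and $C$.
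The links inside the segment show that $u(Y)\ge4$.
Also $1=\lambda(B\cup Y)-\lambda(B)\ge u_C-u_B$, and therefore
\begin{equation}\label{eq:half}
u_B\ge(u(Y)-1)/2>u(Y)/4 .
\end{equation}
We use the same terms for a segment $Y'$ of $B$, with $A$ and $B$ exchanged.

Let $z(Y,Y')$ be the number of vertices that meet $Y$ and $Y'$ but not $C$.
Such a vertex is private to $Y$ or is counted by $\ell(Y)$, and it meets at most two regions of $B$.
So for fixed $Y$, the sum of $z(Y,Y')$ over the chosen $Y'$ is at most $2(u(Y)+2)\le3u(Y)$.
Hence at most $11$ of them have $z(Y,Y')>u(Y)/4$.
The symmetric statement holds as well, and so we can choose $Y$ and $Y'$ with
\[
z:=z(Y,Y')\le\min(u(Y),u(Y'))/4 .
\]

We exchange the two segments.
Let $A'=(A-Y)\cup Y'$ and $B'=(B-Y')\cup Y$.
We claim that
\[
\lambda(B')\le\lambda(B\cup Y)-u(Y')+2z .
\]
We compare the contributions of a vertex $v$ to the two sides.
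If $v$ does not meet $Y'$, they are equal.
If $v$ is counted by $z$, it contributes at least $1$ on the right.
If $v$ meets $Y$, $Y'$, and $C$, it contributes $1$ on the right.
If $v$ meets $Y'$ but not $Y$, then we use that $\partial(B-Y')\subseteq\partial B$, and that a vertex private to $Y'$ lies on $\partial B$ but not on $\partial(B-Y')$.
This proves the inequality.

It follows that $\lambda(B')\le\lambda(B)+1-u(Y')/2\le\lambda(B)$, and symmetrically $\lambda(A')\le\lambda(A)$.
Apply \ref{F2} to $B$ and $Y'$, and then \ref{F1} to $B-Y'$ and $Y$, whose borders omit the corners between $A-Y$ and $C$.
This gives $\psi(B')=\psi(B)+\psi(Y')+\psi(Y)$, where the last two terms are not $*$.
In the same way $\psi(A')=\psi(A)+\psi(Y)+\psi(Y')$.
Finally, by \eqref{eq:half}, some vertex private to $Y$ meets $B$ but not $Y'$.
It has a corner between $Y$ and $B-Y'$, and this corner is not in the border of $(A',B',C)$.
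So $(A',B',C)$ is a reduction, a contradiction.
\end{proof}

\section{Straightening borders into polygons}\label{sec:straight}
We now define the family $\F$. Let
\[
s=6c+64\qquad\text{and}\qquad t_0=c+g+16 .
\]
In this section and the next we assume that $k>2t_0$ and that every singleton is a bond of order at most $k$.

Let $K$ be the border of a tame set or triple.
A \emph{subdivision} of $K$ is a partition of its corners into paths, called \emph{arcs}, each with distinct ends and with all inner nodes of degree $2$ in $K$.
The graph $K$ has minimum degree at least $2$ and cycle rank at most $c$.
So if it contains $x$ vertices, then $\abs K\le2x+2c$.
Moreover, $K$ is the union of at most $3c$ paths and cycles with inner nodes of degree~$2$.
Thus for every positive integer $\ell\ge\abs K/64$, it has a subdivision into at most $s$ arcs with at most $\ell$ corners each.

For each pair of distinct nodes $x,y$ of $\Gamma$ and each $\eta\in\mathbb F_2^g$, fix a shortest $x$--$y$ walk whose corners have $h$-values summing to $\eta$, if there is one.
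It can be found by breadth-first search on $V(\Gamma)\times\mathbb F_2^g$.
The set of corners that it uses an odd number of times is a \emph{geodesic}.
For an arc $\gamma$, let $\pi(\gamma)$ be the geodesic given by the ends of $\gamma$ and by $\eta=h(\gamma)$.
Then $\abs{\pi(\gamma)}\le\abs\gamma$, and $\gamma+\pi(\gamma)$ is a border.
The two sets with this border are the \emph{lenses} of $\gamma$; their order is at most $\abs\gamma$.
A \emph{polygon} is a set whose border is a sum of at most $2s+1$ geodesics.

\begin{lemma}\label{lem:replace}
Take a subdivision of $\partial X$.
For each arc $\gamma$, let $P_\gamma$ be a set of at most $\abs\gamma$ corners such that $\gamma+P_\gamma$ is a border.
Then $\sum_\gamma P_\gamma$ is the border of a set of order at most $\lambda(X)$.
\end{lemma}
\begin{proof}
Let $\gamma$ have $j$ of its two ends in $V$.
It has exactly $(\abs\gamma-j)/2$ inner vertices, and these lie on no other arc.
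In $P_\gamma$, the ends of $\gamma$ have odd degree and all other nodes have even degree.
So $P_\gamma$ contains at most $(\abs{P_\gamma}-j)/2$ vertices apart from these ends.
Summing over the arcs gives the bound.
\end{proof}

To \emph{expand} a set $X$ of order at most $k$, we do the following.
Whenever we add a set to a family, we add its complement as well.
\begin{enumerate}[label=(\arabic*)]
\item Partition $\partial X$ into the borders of bonds $Y_1,\dots,Y_j$. Add these bonds to a family $\C$. Add them, the set $X$, and all the sets $Y_1\sd\cdots\sd Y_i$ to $\F$.
\item For each of these bonds $Y$ of order at least $t_0$, fix a subdivision $\Pi_Y$ of $\partial Y$ into at most $s$ arcs with at most $\abs{\partial Y}/32$ corners each. Replace its arcs $\gamma$ by $\pi(\gamma)$ one at a time, and add to $\F$ the sets with the resulting borders. Then expand a lens of each arc.
\end{enumerate}
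We obtain $\F$ and $\C$ by expanding $\emptyset$, all singletons, and all polygons of order at most $k$.
The expanded sets, the members of $\C$, and their complements are called \emph{primary}.

All members of $\F$ have order at most $k$.
For the lenses in step~(2) this follows from $\abs{\partial Y}\le2\lambda(Y)+2c$, and for the other sets in that step from Lemma~\ref{lem:replace}.
If $\abs{\partial X}=L$, then the lenses arising directly from $X$ have borders of size at most $L/16$ each and at most $2L$ in total.
So one expansion takes time $2^{O(g)}n^{O(1)}$, including all recursive calls.
There are at most $n^{O(1)}2^g$ geodesics, and therefore $\F$ can be constructed in time $2^{O(g^2)}n^{O(g+1)}$.

Suppose that the marking procedure has been run on $\F$ without marking $E$.

\begin{proposition}\label{prop:straight}
Let $t_0\le t\le k$ and $w=\min(2t,k)$.
Let $\varphi$ be a total $(t-1)$-parity that equals $\chi$ on the primary sets of order less than $t$.
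Then there is a $w$-parity $\psi$ with the following properties.
\begin{enumerate}[label=\rm(\roman*),nosep]
\item $\psi=\varphi$ on the sets of order less than $t$.
\item $\psi=\chi$ on the members of $\C$ of order at most $w$.
\item If $\psi(X)=*$, then some polygon of order at most $\lambda(X)$ is undecided.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a subdivision \emph{admissible} if it has at most $s$ arcs, each with at most $t/4$ corners.
The border of a tame set or triple of order at most $w$ has at most $6t+2c\le8t$ corners, so it has an admissible subdivision.
For an arc $\gamma$ with at most $t/4$ corners, let $D_\gamma$ be its lens with $\varphi(D_\gamma)=0$.
For a subdivision $\Pi$ of $\partial X$ into such arcs, let $X^\Pi$ be the symmetric difference of $X$ and all $D_\gamma$ with $\gamma\in\Pi$.
Its border is $\sum_{\gamma\in\Pi}\pi(\gamma)$, and its order is at most $\lambda(X)$ by Lemma~\ref{lem:replace}.
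For a tame set $X$ of order at most $w$, we define
\[
\psi(X)=\chi(X^\Pi),\qquad\text{where $\Pi$ is an admissible subdivision of $\partial X$.}
\]

We show that this does not depend on $\Pi$.
Two admissible subdivisions have a common refinement $\Pi'$ with at most $2s$ arcs, so it is enough to prove $\chi(X^{\Pi'})=\chi(X^\Pi)$.
Let $\gamma\in\Pi$ be divided into $\gamma_1,\dots,\gamma_j\in\Pi'$, and let $D=D_\gamma\sd D_{\gamma_1}\sd\cdots\sd D_{\gamma_j}$.
Every initial part of this symmetric difference has a border of size at most $2\abs\gamma$, and hence order less than $t$.
By Lemma~\ref{lem:add}, $\varphi(D)=0$.
As $\partial D=\pi(\gamma)+\sum_i\pi(\gamma_i)$, the set $D$ is a polygon, and so $\chi(D)=0$.
We pass from $X^{\Pi'}$ to $X^\Pi$ by taking the symmetric difference with one such set $D$ for each arc of $\Pi$.
All intermediate sets are polygons, of order at most $\lambda(X)$ by Lemma~\ref{lem:replace}.
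Now \eqref{eq:xor} shows that $\chi$ stays constant.

Let $(A,B,C)$ be a tame triple of order at most $w$, and let $\Pi$ be an admissible subdivision of its border.
Each arc is contained in exactly two of $\partial A,\partial B,\partial C$ and has no corner in the third.
So $\Pi$ restricts to admissible subdivisions of the three borders, and $A^\Pi\sd B^\Pi\sd C^\Pi=E$.
By \eqref{eq:xor}, $\psi$ is consistent on $(A,B,C)$.

If $X$ is tame and $\lambda(X)<t$, then Lemmas~\ref{lem:add} and~\ref{lem:replace}, applied one arc at a time, give $\varphi(X)=\varphi(X^\Pi)=\chi(X^\Pi)=\psi(X)$.
So we can extend $\psi$ by Proposition~\ref{prop:extend}, and we obtain (i) and (iii).

It remains to prove (ii) for $Y\in\C$.
If $\lambda(Y)<t_0$, it follows from (i).
Otherwise $\Pi_Y$ is admissible, since $\abs{\partial Y}\le8t$.
Its lenses are primary, so $\chi(D_\gamma)=0$ for all $\gamma\in\Pi_Y$.
The sets added in step~(2) lead from $Y$ to $Y^{\Pi_Y}$, and \eqref{eq:xor} gives $\chi(Y)=\chi(Y^{\Pi_Y})=\psi(Y)$.
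\end{proof}

\section{Finding a cut with two titanic sides}\label{sec:titanic}
Call a bond \emph{safe} if both of its sides are titanic and have at least two elements.
For sets of order less than $t_0$ we can afford the test of Korhonen and Oum.

\begin{lemma}\label{lem:base}
Given a set $X$ of order less than $t_0$, in time $n^{O(t_0)}$ we can find either a safe bond or a $2t_0$-cover of a side of $X$.
\end{lemma}
\begin{proof}
Given $2t_0$-covers of a side of $P$ and a side of $Q$, Lemma~\ref{lem:cover} provides one for a side of $P\sd Q$, as long as $\lambda(P\sd Q)\le2t_0$.
By partitioning $\partial X$ into at most $n$ borders of bonds, we therefore reduce to the case that $X$ is a bond.
We may assume that neither side is a singleton.
Apply Theorem~\ref{thm:KO}(ii) to both sides.
If both are titanic, then $X$ is safe.
Otherwise one side has a tripartition $(X_1,X_2,X_3)$ into sets of smaller order.
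We treat these three sets recursively and combine the results, using $\lambda(X_1\cup X_2)\le2t_0$.
The recursion has depth at most $t_0$.
\end{proof}

For larger orders, the marking procedure takes the place of that test.

\begin{proposition}\label{prop:key}
Suppose that the branch-width of $H$ exceeds $2t_0$.
Suppose that the marking procedure starts with a $2t_0$-cover of a side of every member of $\F$ of order less than $t_0$, and that it does not mark $E$.
\begin{enumerate}[label=\rm(\roman*),nosep]
\item If $\C$ has an undecided member of order less than $k/2$, then every undecided member of $\C$ of least order is a safe bond.
\item Otherwise, the branch-width of $H$ exceeds $k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $t$ be the least order of an undecided member of $\C$ in case (i), and let $t=\lceil k/2\rceil$ in case~(ii).
Then $t\ge t_0$.
We show by induction that for $t_0\le j\le t$ there is a total $(j-1)$-parity that equals $\chi$ on the primary sets of order less than $j$.

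For $j=t_0$, take the tangle $\mathcal T$ given by Theorem~\ref{thm:tangle} with $w=2t_0$.
For a set $X$ of order less than $t_0$, let $\varphi(X)=0$ if $X\in\mathcal T$, and $\varphi(X)=1$ otherwise.
Exactly two parts of a triple of order less than $t_0$ belong to $\mathcal T$, so $\varphi$ is a total $(t_0-1)$-parity.
All $2t_0$-branched sets belong to $\mathcal T$, and so do their subsets of order at most $2t_0$.
Hence $\varphi$ agrees with $\chi$.

Suppose that the statement holds for some $j<t$, and let $\psi$ be the parity given by Proposition~\ref{prop:straight} applied to $j$.
Let $X\ne\emptyset,E$ be a primary set of order at most $j$.
For suitable sides $Y_1,\dots,Y_r$ of the bonds found when expanding $X$, we have $X=Y_1\sd\cdots\sd Y_r$; if $X\in\C$, take $r=1$.
These bonds belong to $\C$ and have order less than $t$, so they are not undecided.
By \eqref{eq:xor}, $\chi(X)=\sum_i\chi(Y_i)\ne*$.
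In particular no polygon of order at most $j$ is undecided, and so the restriction of $\psi$ to the sets of order at most $j$ is total by Proposition~\ref{prop:straight}(iii).
Lemma~\ref{lem:add} and Proposition~\ref{prop:straight}(ii) now give $\psi(X)=\sum_i\psi(Y_i)=\chi(X)$.
This completes the induction.

Let $\psi$ be the parity given by Proposition~\ref{prop:straight} applied to $t$.
In case (ii) it is a $k$-parity.
The singletons are marked members of $\C$, so $\psi$ vanishes on them, and Lemma~\ref{lem:no} applies.

In case (i), $\psi$ is a $2t$-parity.
Let $X\in\C$ be undecided and of order $t$.
Neither side of $X$ is a singleton, and $\psi(X)=*$.
Suppose that a side of $X$ has a tripartition $(X_1,X_2,X_3)$ into sets of order less than $t$.
None of the three has value $*$.
Since $\lambda(X_1\cup X_2)<2t$, consistency shows first that $\psi(X_1\cup X_2)\ne*$ and then that $\psi(X)\ne*$.
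This is a contradiction, so both sides are titanic.
\end{proof}

\section{Algorithm}\label{sec:alg}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to give an algorithm that, for a given $k\le n$, finds a branch-decomposition of width at most $k$ or reports that none exists.
We discard vertices that lie in no hyperedge.
We may assume that $\abs E\ge3$, and that every singleton has order at most $k$, since otherwise there is no such decomposition.

Suppose that for some $e\in E$, the set $E-\{e\}$ has a partition into nonempty sets $P$ and $Q$ such that no vertex meets both.
Then we recurse on the two subhypergraphs with hyperedge sets $P\cup\{e\}$ and $Q\cup\{e\}$.
Their branch-widths are at most that of $H$.
Conversely, given decompositions of both of width at most $k$, we identify their two leaves $e$ and attach a new leaf $e$ to the identified node.
The result has width at most $k$, because a vertex outside $e$ meets only one of $P$ and $Q$.

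So we may assume that there is no such $e$.
Then the incidence graph is connected.
For each $e$, the hyperedges other than $e$ at any vertex are consecutive around that vertex, so $E-\{e\}$ is one region of $\partial\{e\}$.
Thus every singleton is a bond.
We proceed as follows.
\begin{enumerate}[label=(\arabic*)]
\item Apply Theorem~\ref{thm:KO}(iii) with width $\min(k,2t_0)$. If it finds a decomposition, output it. If it does not and $k\le2t_0$, report that none exists.
\item Construct $\F$ and $\C$. Apply Lemma~\ref{lem:base} to each member of $\F$ of order less than $t_0$. If a safe bond is found, go to step~(5).
\item Run the marking procedure, starting from the covers found in step~(2). If $E$ is marked, output the decomposition given by its cover.
\item If $\C$ has no undecided member of order less than $k/2$, report that no decomposition exists. Otherwise choose an undecided member of least order.
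\item We now have a safe bond $X$. Recurse on $H\lhd X$ and $H\lhd\co X$. Glue the two decompositions if both exist, and otherwise report that none exists.
\end{enumerate}
Step~(4) is correct by Proposition~\ref{prop:key}, and step~(5) by Theorem~\ref{thm:KO}(i).
By Lemma~\ref{lem:regions}(i), all recursive instances are embedded with Euler genus at most $g$.

Each recursive step replaces an instance with $m$ hyperedges by two instances that have fewer than $m$ hyperedges each and at most $m+2$ together.
So there are $O(\abs E)$ instances, each of size at most $n$.
As $t_0=O(g+1)$, the work on each instance takes time $2^{O(g^2)}n^{O(g+1)}$.
\end{proof}

\section{Application to carving-width and tree-width}\label{sec:app}
The \emph{carving-width} of a graph $G$ is defined like branch-width, except that the leaves of the tree are the vertices of $G$, and the order of a vertex set is the number of edges leaving it.

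\begin{proof}[Proof of Corollary~\ref{cor:carving}]
Let $H$ have a vertex for each edge of $G$, and for each vertex of $G$ a hyperedge consisting of its incident edges.
The branch-width of $H$ is the carving-width of $G$, and the two have the same incidence graph.
Apply Theorem~\ref{thm:main}.
\end{proof}

For a graph with an edge, of branch-width $k$ and tree-width $t$, Robertson and Seymour~\cite{RS10} proved that $k\le t+1\le\max(3k/2,2)$, and their proof converts the decompositions in polynomial time.
So Theorem~\ref{thm:main} has the following consequence, in which the ratio does not depend on the surface.

\begin{corollary}
For every fixed $g$, given a graph of Euler genus at most $g$ and tree-width $t$, we can find a tree-decomposition with bags of size at most $\frac32(t+1)$ in polynomial time.
\end{corollary}

\section{Concluding Remarks}\label{sec:conclusion}
The exponent of our running time grows with $g$ because we enumerate polygons with $O(g+1)$ sides.
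We do not know whether branch-width is fixed-parameter tractable when parameterized by the genus alone.

It is also natural to look beyond surfaces.
Apex vertices are an obstacle to our method: replacing an arc by a geodesic may move an edge at an apex to the other side of the cut, and then Lemma~\ref{lem:replace} fails.

\begin{problem}
Can branch-width be computed in polynomial time on every proper minor-closed class of graphs?
\end{problem}

\end{document}
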